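\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\ld}{\underline{d}}
\newcommand{\ud}{\overline{d}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}

\title{The sharp relation between the Hausdorff and packing dimensions of harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:}
Let $n\ge3$, and let $n-b_n$ be the supremum of the Hausdorff dimensions of harmonic measures in $\R^n$. We prove that, in every domain, the lower and upper local dimensions $s$ and $t$ of harmonic measure satisfy
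\[
\frac nt-1\ \ge\ \frac{b_n}{2-b_n}\Big(1-\frac{n-2}{s}\Big)
\]
almost everywhere. Conversely, every pair with $n-2\le s\le t$ that satisfies this inequality occurs. Thus harmonic measure can have packing dimension $n$ only if its lower Hausdorff dimension has the least possible value $n-2$. For domains with the capacity density condition the packing dimension is at most $n-b_n$, and this bound is optimal.

\vspace{3mm}
\noindent\textbf{Key Words:} harmonic measure; packing dimension; Bourgain's constant; balayage; capacity density condition; entropy.

\vspace{3mm}
\noindent\textbf{AMS Mathematics Subject Classification:} Primary 31B15; Secondary 28A78, 60J45.

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a domain, bounded or not, whose complement is not polar. Let $\omega$ be its harmonic measure, that is, the exit distribution of Brownian motion started at a fixed point $x_0\in\Omega$. The problem studied here is to find the possible values, at $\omega$-typical points, of the local dimensions
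\begin{equation}\label{locdim}
\ld(x)=\liminf_{r\to0}\frac{\log\omega(B(x,r))}{\log r},\qquad
\ud(x)=\limsup_{r\to0}\frac{\log\omega(B(x,r))}{\log r}.
\end{equation}
The essential suprema of $\ld$ and $\ud$ are the Hausdorff dimension $\dim_H\omega$ and the packing dimension $\dim_P\omega$. The essential infimum of $\ld$ is the lower Hausdorff dimension (see \cite[Chapter 10]{Fal}). Put
\[
d_n=\sup_\Omega\dim_H\omega,\qquad b_n=n-d_n .
\]
Bourgain \cite{Bou} proved that $b_n>0$, and Wolff \cite{Wol} proved that $b_n<1$. Albert, Badger and Genschaw \cite[Challenge 7]{ABG} asked whether the packing dimension also drops below $n$, and if so, whether the optimal drop is again $b_n$. Guill\'en-Mola \cite{GM} then constructed, in every dimension, a domain with $\dim_P\omega=n$. So there is no drop in general. It remains to decide when there is one, and how large it is.

\vskip 0.3cm

We answer both questions. For every domain and $\omega$-a.e.\ $x$, we show that the pair $(s,t)=(\ld(x),\ud(x))$ satisfies
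\begin{equation}\label{main}
n-2\le s\le t,\qquad \frac nt-1\ \ge\ \frac{b_n}{2-b_n}\Big(1-\frac{n-2}{s}\Big).
\end{equation}
Conversely, for each solution of \eqref{main} there is a domain in which $(\ld,\ud)=(s,t)$ almost everywhere (Theorem \ref{T:main}). In the coordinates $(1/s,1/t)$ the region \eqref{main} is a triangle, whose corners correspond to
\[
(s,t)=(n-2,\,n-2),\quad (n-2,\,n),\quad (d_n,\,d_n).
\]
In particular the packing dimension drops as soon as the lower Hausdorff dimension exceeds $n-2$. We also prove that
\begin{equation}\label{cdcsup}
\sup\{\dim_P\omega:\ \Omega\text{ satisfies the capacity density condition}\}=n-b_n
\end{equation}
(Theorem \ref{T:cdc}). Within this class, therefore, both parts of the question in \cite{ABG} have a positive answer for $n\ge3$. The bound $\dim_P\omega\le n-b_n$ applies, for example, to all NTA domains.

\vskip 0.3cm

The planar theory goes back to Carleson \cite{Car}, Makarov \cite{Mak} and Jones and Wolff \cite{JW}. Housworth proved the packing version of Makarov's theorem for simply connected domains (see \cite[Section 2]{ABG}). Batakis and Havard \cite{BH} studied both dimensions for non-autonomous planar Cantor sets. For $n\ge3$, explicit lower bounds for $b_n$ were found in \cite{BG,ABG}, and the recent preprints \cite{Gap,Univ} give bounds that do not depend on $n$. These results concern only the Hausdorff dimension. Through \eqref{main} and \eqref{cdcsup}, each of them now yields a bound for the packing dimension. We do not improve the known estimates of $b_n$, whose value remains open, and we do not treat $n=2$.

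\vskip 0.3cm

To bound $\ld(x)$ from above it suffices to find one sequence of scales at which $\omega$ is concentrated. To bound $\ud(x)$ one must control every scale. As noted in \cite{ABG}, Bourgain's argument relies on Frostman's lemma and does not adapt easily to this task. By \cite{GM}, the ball masses admit no useful bound at all scales. We work instead with the local potential
\[
W(x,r)=(n-2)\int_0^r\omega(B(x,\varrho))\,\varrho^{1-n}\,d\varrho ,
\]
which is a spherical mean of the Green function. Our central estimate is that, in every domain and for $\omega$-a.e.\ $x$,
\begin{equation}\label{key}
W(x,r)\ge r^{\,2-b_n+o(1)}\qquad\text{as }r\to0 .
\end{equation}
To prove it, we show that faster decay over a long range of scales could be copied into a finite configuration of small obstacles. Iterating that configuration would give a Cantor set whose harmonic measure has Hausdorff dimension larger than $d_n$. The copying is possible because stopping Brownian motion on a set does not increase the total variation of a signed initial measure. So errors in the Laplacian need only be small in total variation, even where the Green function is extremely small.

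Several of the tools have a history. Replacing a killing rate by small obstacles of matching capacity is the idea of Kac \cite{Kac} and of Rauch and Taylor \cite{RT}. Carleson \cite{Car} studied harmonic measure on Cantor sets through entropy, and Wolff \cite{Wol} obtained his examples by iterating a configuration with an entropy gain. The passage from finitely many scales to almost sure statements follows the method of local entropy averages \cite{HS,SSS}. The forms of these tools that we need are proved below.

\vskip 0.3cm

Section 2 fixes the notation and defines the finite configurations, which we call templates. Section 3 contains estimates for balayage and for dyadic cubes. In Section 4 we compute the dimensions of harmonic measure on Cantor sets built from templates. Section 5 treats arbitrary domains and ends with the two main theorems.

\section{Framework}

Throughout, $n\ge3$, logarithms are to base $2$, and $B(x,r)$ is the closed ball. Positive constants $c,C$ depend only on $n$ unless a subscript shows otherwise. We fix $R=8\sqrt n$, and we let $q$ be the least integer with $2^q\ge4\sqrt n$.

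We use classical potential theory as presented in \cite{Lan,PS}. For a finite signed measure $\nu$, let $\|\nu\|$ be its total variation and put
\[
U^\nu(x)=\int|x-y|^{2-n}\,\nu(dy).
\]
Integrable functions are identified with measures. Let $L$ be the positive multiple of $\Delta$ for which $LU^\nu=-\nu$. A compact set $K$ has an equilibrium measure $\mu_K$, with $U^{\mu_K}\le1$ everywhere and $U^{\mu_K}=1$ quasi-everywhere (q.e.) on $K$. Its mass is the capacity $\cp K$. Capacity is continuous along decreasing sequences of compact sets.

Let $X$ be Brownian motion and $T_K$ its hitting time of a closed set $K$. The balayage of $\nu$ onto $K$ is
\[
\nu^K=\int P_y(X_{T_K}\in\cdot\,,\ T_K<\infty)\,\nu(dy).
\]
If $\nu\ge0$, then $U^{\nu^K}\le U^\nu$, with equality q.e.\ on $K$. For signed $\nu$ and compact $K$,
\begin{equation}\label{bal}
\|\nu^K\|\le\|\nu\|,\qquad \nu^K(K)=\int U^{\mu_K}\,d\nu .
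\end{equation}
Harmonic measure $\omega$ is the balayage onto $\Omega^c$ of the unit mass at $x_0$. The Green function $u=|\cdot-x_0|^{2-n}-U^\omega$ is nonnegative and subharmonic in $\R^n\setminus\{x_0\}$, and $Lu=\omega$ there. It vanishes q.e.\ on $\Omega^c$, and hence $\omega$-a.e.

Suppose that $u\ge0$ is subharmonic near $B(x,r)$, and let $\nu=Lu$. By Jensen's formula, the mean of $u$ over $\partial B(x,r)$ is $u(x)+W_\nu(x,r)$, where
\[
W_\nu(x,r)=(n-2)\int_0^r\nu(B(x,\varrho))\,\varrho^{1-n}\,d\varrho .
\]
Comparison with the Poisson integral gives
\begin{equation}\label{jensen}
c\sup_{B(x,r/2)}u\ \le\ u(x)+W_\nu(x,r)\ \le\ \sup_{B(x,r)}u .
\end{equation}

We also use the following law of large numbers. Let $(\F_k)$ be a filtration and $T$ a fixed integer. If $Y_k$ is $\F_{k+T}$-measurable and $\sum k^{-2}E Y_k^2<\infty$, then
\begin{equation}\label{lln}
\sum_{k\le N}\big(Y_k-E[Y_k\mid\F_k]\big)=o(N)\qquad\text{a.s.}
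\end{equation}
This is the strong law for martingale differences, applied to each residue class modulo $T$.

\begin{dfn}
A domain $\Omega$ satisfies the \emph{capacity density condition} (CDC) if there are $c_\Omega,r_\Omega>0$ such that $\cp(\Omega^c\cap B(x,r))\ge c_\Omega r^{n-2}$ for all $x\in\partial\Omega$ and $r\le r_\Omega$.
\end{dfn}

\begin{dfn}
For $n-2\le d\le n$, let $\mathcal R(d)$ be the set of pairs $(s,t)$ of the form
\begin{equation}\label{param}
\frac1s=\frac{\beta}{n-2}+\frac{1-\beta}{d},\qquad
\frac1t=\frac1s-\beta\vartheta\Big(\frac1{n-2}-\frac1n\Big),\qquad \beta,\vartheta\in[0,1].
\end{equation}
\end{dfn}

The points $(1/s,1/t)$ in \eqref{param} fill the triangle with vertices $(\frac1{n-2},\frac1{n-2})$, $(\frac1{n-2},\frac1n)$ and $(\frac1d,\frac1d)$. Writing down its three sides shows that $\mathcal R(d_n)$ is exactly the region \eqref{main}.

\vskip 0.3cm

In the next definition $\delta_0\le1/(8R)$ is a constant depending only on $n$. It is taken small enough for Lemmas \ref{L:step} and \ref{L:isol}.

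\begin{dfn}\label{D:template}
Let $0<\delta\le\delta_0$. A \emph{$\delta$-template} consists of a function $f\in C_c^\infty(\R^n)$, finitely many disjoint balls $B_i=B(x_i,s_i)\subset B(0,R)$, and weights $p_i>0$ with $\sum p_i=1$, subject to two conditions. Put $v=1-U^f$, and let $\sigma_i$ be the uniform probability measure on $B_i$.
\begin{itemize}
\item[(T1)] $\|f-\sum_ip_i\sigma_i\|\le\delta$.
\item[(T2)] The numbers $\lambda_i=v(x_i)$ are positive, and $\rho_i=(p_i/\lambda_i)^{1/(n-2)}$ satisfies
\[
\rho_i\le\delta s_i,\qquad \rho_i|\nabla v|+\rho_i^2|f|\le\delta\lambda_i\quad\text{on }B_i .
\]
\end{itemize}
To a template we attach the numbers
\[
H=\sum_ip_i\log\frac1{p_i},\qquad \chi=\sum_ip_i\log\frac1{\rho_i},\qquad \Lambda=\max_i\log\frac1{\rho_i}.
\]
A $\delta$-template is \emph{$\e$-fine} if $1+\delta\Lambda\le\e\chi$. Finally, put
\begin{equation}\label{defD}
D=\lim_{\e\downarrow0}\ \sup\{H/\chi:\ \text{the template is $\e$-fine}\}.
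\end{equation}
\end{dfn}

\begin{remark}\label{R:basic}
(i) We have $\rho_i\le1/8$, and $\sum\rho_i^n\le1$ because the balls are disjoint. Hence there are at most $2^{n\Lambda}$ balls, $1\le\chi\le\Lambda$, and $H\le n\chi$ by Jensen's inequality. In particular $D\le n$, and $\delta\le\e$ for an $\e$-fine template.

(ii) The definition of $\rho_i$ gives
\begin{equation}\label{gain}
H-(n-2)\chi=\sum_ip_i\log\frac1{\lambda_i}.
\end{equation}

(iii) Lemma \ref{L:dust} shows that $\e$-fine templates exist and that $D\ge n-2$. In Theorem \ref{T:main} we will identify $D$ with $d_n$.
\end{remark}

\section{Preliminary results}

This section compares templates with equilibrium measures, explains how to produce templates, and records some facts about dyadic cubes.

\begin{lem}\label{L:bal}
(i) Let $\mu,\sigma$ be finite positive measures on a compact set $K$, both with bounded potential. Let $e$ be a bounded function with compact support. If $U^\mu=U^\sigma+U^e$ q.e.\ on $K$, then $\mu=\sigma+e^K$.

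(ii) Let $z$ be smooth near $B(x,2R\rho)$, and suppose $|z|+\rho|\nabla z|+\rho^2|Lz|\le a$ on that ball. Then there is $e\in C_c^\infty(\R^n)$ with $\|e\|\le Ca\rho^{n-2}$ such that $U^e=z$ on $B(x,R\rho)$ and $U^e=0$ outside $B(x,2R\rho)$.
\end{lem}

\begin{proof}
(i) The signed measure $\mu-\sigma-e^K$ is a difference of measures of finite energy on $K$. Its potential vanishes q.e.\ on $K$. So its energy is zero, and it vanishes.

(ii) Take $e=-L(\zeta z)$, where $\zeta$ is a standard cutoff function for the two balls.
\end{proof}

\vskip 0.3cm

The next lemma explains Definition \ref{D:template}. If a set of capacity close to $1$ is scaled by $\rho_i$ and placed at each $x_i$, then the copies receive masses close to $p_i$.

\begin{lem}\label{L:step}
There is $\theta_0=\theta_0(n)>0$ with the following property. Consider a $\delta$-template and a compact set $E\subset B(0,R)$ with $a:=\cp E\ge1/2$. Put $K_i=x_i+\rho_iE$, $K=\bigcup_iK_i$ and $a'=\cp K$. Then
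\[
a'\ge\frac12,\qquad |a'-1|\le(1-\theta_0)|a-1|+C\delta,\qquad
\sum_i\Big|\frac{\mu_K(K_i)}{a'}-p_i\Big|\le C(\delta+|a-1|).
\]
\end{lem}

\begin{proof}
Note that $a\le R^{n-2}$ and $\cp K_i=ap_i/\lambda_i$. So the probability measure $\nu_i=\mu_{K_i}/\cp K_i$ satisfies $ap_iU^{\nu_i}=\lambda_i$ q.e.\ on $K_i$.

Let $\sigma_i'$ be the convolution of $\nu_i$ with the uniform probability measure on $B(0,s_i-R\rho_i)$. It is supported in $B_i$, and $U^{\sigma_i'}=U^{\nu_i}$ outside $B_i$ by Newton's theorem. Its density is at most $|B(0,s_i-R\rho_i)|^{-1}$, with equality on $B(x_i,s_i-2R\rho_i)$. Hence $\|\sigma_i'-\sigma_i\|\le C\delta$, and
\[
z_i=v-\lambda_i+ap_iU^{\sigma_i'}
\]
is smooth near $B(x_i,2R\rho_i)$. Since $p_is_i^{2-n}=\lambda_i(\rho_i/s_i)^{n-2}\le\delta\lambda_i$, condition (T2) gives
\[
|z_i|+\rho_i|\nabla z_i|+\rho_i^2|Lz_i|\le C\delta\lambda_i\quad\text{on }B(x_i,2R\rho_i).
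\]
Lemma \ref{L:bal}(ii) provides $e_i$ with $\|e_i\|\le C\delta p_i$, with $U^{e_i}=z_i$ on $K_i$, and with $U^{e_i}=0$ outside $B_i$. Set
\[
\sigma=a\sum_ip_i\nu_i,\qquad e=f-a\sum_ip_i\sigma_i'+\sum_ie_i,\qquad \pi=\sum_ip_i\sigma_i .
\]
Quasi-everywhere on $K_i$ we have
\[
U^\sigma+U^e=1-v+ap_i\big(U^{\nu_i}-U^{\sigma_i'}\big)+z_i=1 .
\]
So $\mu_K=\sigma+e^K$ by Lemma \ref{L:bal}(i). By (T1), $\|e-(1-a)\pi\|\le C\delta$. Thus \eqref{bal} yields
\begin{equation}\label{onestep}
\|\mu_K-\sigma-(1-a)\pi^K\|\le C\delta .
\end{equation}
Taking total masses, we find
\[
|a'-(1-\theta)a-\theta|\le C\delta,\qquad\text{where }\ \theta=\int U^{\mu_K}d\pi\in[(2R)^{2-n}a',\,1].
\]
In particular $a'\ge\frac12+\frac\theta2-C\delta$. For small $\delta_0$ this gives first $a'\ge1/4$, then $\theta\ge\theta_0:=(2R)^{2-n}/4$, and then $a'\ge1/2$. The second assertion follows at once, and the third follows from \eqref{onestep}.
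\end{proof}

\begin{lem}\label{L:isol}
Let $K$ be compact and $\delta\le\delta_0$. Suppose that $F=K\cap B(x,\rho/\delta)$ is contained in $B(x,R\rho)$, that $\cp F\ge\rho^{n-2}/2$, and that $\mu_K(F)>0$. Then
\[
\Big\|\frac{\mu_K|_F}{\mu_K(F)}-\frac{\mu_F}{\cp F}\Big\|\le C\delta,\qquad
\frac{\mu_K(E)}{\mu_K(F)}\le C\,\frac{\cp E}{\cp F}\quad\text{for compact }E\subset F .
\]
\end{lem}

\begin{proof}
Let $\varphi=1-U^{\mu_K|_{K\setminus F}}$. Then $\varphi\ge U^{\mu_K|_F}>0$, with equality q.e.\ on $F$, and $\varphi$ is harmonic in the interior of $B(x,\rho/\delta)$. By the gradient estimate for positive harmonic functions, Lemma \ref{L:bal}(ii) applies to $z=\varphi-\varphi(x)$ with $a=C\delta\varphi(x)$. Lemma \ref{L:bal}(i) then gives
\[
\|\mu_K|_F-\varphi(x)\mu_F\|\le C\delta\varphi(x)\cp F .
\]
For small $\delta_0$ this proves the first claim and shows that $\mu_K(F)\ge\frac12\varphi(x)\cp F$. The second claim follows from
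\[
\mu_K(E)=\int U^{\mu_K|_E}\,d\mu_E\le\int\varphi\,d\mu_E\le C\varphi(x)\cp E .\qedhere
\]
\end{proof}

\vskip 0.3cm

We turn to the construction of templates. Let $f\in C_c^\infty(\R^n)$ and $v=1-U^f$. Call a point $y$ \emph{$\ell$-regular} if
\[
0<\ell^2f(y)\le v(y),\qquad\text{and}\qquad \ell|\nabla v|\le v(y),\quad \ell|\nabla f|\le f(y)\quad\text{on }B(y,\ell).
\]
For each $\delta>0$ fix a finite family of disjoint closed balls in the open unit cube, of total volume at least $1-\delta$. We call this family, and its similar copy in any other cube, the \emph{$\delta$-packing}.

\begin{lem}\label{L:discr}
For every sufficiently small $\delta>0$ there is $c_\delta>0$ with the following property. Let $f\in C_c^\infty$ be supported in $B(0,\sqrt n)$, with $\int f\ge4^{2-n}$. Let $\mathcal V$ be a finite family of non-overlapping cubes such that
\[
\int_{\R^n\setminus\bigcup\mathcal V}|f|\le\delta\int f .
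\]
Assume that each $V\in\mathcal V$ contains an $\ell_V$-regular point and has side at most $c_\delta\ell_V$. Let $B(y_i,t_i)$ be the balls of the $\delta$-packings of these cubes, and put
\[
m_i=\int_{B(y_i,t_i)}f,\qquad m=\sum_im_i .
\]
Then $|m-\int f|\le C\delta\int f$. After $v$ and the balls are dilated by the factor $m^{-1/(n-2)}\le8$, they form a $C\delta$-template with $p_i=m_i/m$ and $\lambda_i=v(y_i)$.
\end{lem}

\begin{proof}
Take $c_\delta\le\delta$. On each $V$, the functions $f$ and $v$ are positive and are constant up to a factor $1\pm Cc_\delta$. Replace $f$ by its average on each ball, and by zero outside the balls. This changes $f$ by at most $C\delta\int f$ in $L^1$. The estimate for $m$ follows, and so does $m\ge8^{2-n}$.

Under dilation by $\tau=m^{-1/(n-2)}$, the functions become $v(\cdot/\tau)$ and $\tau^{-2}f(\cdot/\tau)$, and masses are multiplied by $1/m$. So (T1) holds, and the balls lie in $B(0,R)$.

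Condition (T2) can be checked before the dilation, with $r_i=(m_i/v(y_i))^{1/(n-2)}$ in place of $\rho_i$. For a ball in $V$,
\[
r_i^{n-2}\le Ct_i^n\ell_V^{-2}\le Cc_\delta^2t_i^{n-2}.
\]
So $r_i\le\delta t_i$ if $c_\delta$ is small. Then $r_i|\nabla v|+r_i^2f\le Cc_\delta v(y_i)$ on the ball.
\end{proof}

\begin{lem}\label{L:dust}
For each $\delta\le\delta_0$ and each integer $l\ge l_\delta$ there is a $\delta$-template $\mathcal D(\delta,l)$ in which
\[
p_i,\ \ s_i^n,\ \ \rho_i^{n-2}\ \in\ [\,C_\delta^{-1}2^{-nl},\ C_\delta2^{-nl}\,]\qquad\text{for all }i .
\]
Consequently $\e$-fine templates exist for every $\e>0$, and $D\ge n-2$.
\end{lem}

\begin{proof}
Fix a smooth radial $f\ge0$ supported in $\{1<|x|<\sqrt n\}$, with $\int f=1/2$. Then $1/2\le v\le1$. For $\tau>0$, all points of $\{f\ge\tau\}$ are $\ell$-regular for one $\ell=\ell(\tau)$. Moreover $\int_{\{f<\tau\}}f\to0$ as $\tau\to0$. Choose $\tau$ small in terms of $\delta$, and apply Lemma \ref{L:discr}, with $\delta/C$ in place of $\delta$, to the dyadic cubes of side $2^{-l}$ that meet $\{f\ge\tau\}$. This gives the stated bounds.

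As $l\to\infty$ we have $\chi\to\infty$, $\Lambda/\chi\to1$ and $H/\chi\to n-2$. So $\mathcal D(\delta,l)$ is $2\delta$-fine for large $l$, and the last assertion follows.
\end{proof}

\vskip 0.3cm

Now let $\omega$ be any Borel probability measure on $\R^n$. Given a translate of the dyadic grid, let $Q_k(x)$ be the half-open cube of side $2^{-k}$ that contains $x$. Let $\F_k$ be the $\sigma$-field generated by these cubes. For $k\ge0$ put
\begin{equation}\label{defh}
h_k=-\log\omega(Q_k(x)),\quad \bar h_k=-\log\omega(B(x,2^{-k})),\quad
\Theta_k=\log\frac{\omega(B(x,2^{q-k}))}{\omega(Q_{k+q}(x))}.
\end{equation}

\begin{lem}\label{L:grid}
The grid can be chosen so that the following hold for $\omega$-a.e.\ $x$.
\begin{itemize}
\item[(a)] The point $x$ lies on the boundary of no cube. For each $j\ge1$, the set of $k$ with $\dist(x,\partial Q_k(x))<2^{-k-j}$ has upper density at most $2n2^{-j}$.
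\item[(b)] $\limsup_{N\to\infty}N^{-1}\sum_{k\le N}\Theta_k^2\le C$. In particular $\Theta_k=o(k)$ and $\bar h_k=h_k+o(k)$.
\item[(c)] $h_k\le h_i+n(k-i)+o(k)$, uniformly in $0\le i\le k$. The same is true for $\bar h$.
\end{itemize}
\end{lem}

\begin{proof}
Under Lebesgue measure, the binary digits of the coordinates of $x$ are independent fair bits. Let $s_k$ be the least $s>q$ such that, in each coordinate, the digits numbered $k-s+1,\dots,k-q$ are not all equal. If the digits are extended to a two-sided independent sequence, then $(s_k)$ is stationary and ergodic, with exponential tails. By the ergodic theorem, Lebesgue-a.e.\ $x$ satisfies (a) and
\begin{equation}\label{sk}
\limsup_{N\to\infty}\frac1N\sum_{k\le N}(s_k+q)^8\le C .
\end{equation}
For large $k$ we then have $s_k<k$, so the extension plays no role, and $B(x,2^{q-k})\subset Q_{k-s_k}(x)$. By Fubini's theorem we can translate the grid so that these properties hold for $\omega$-a.e.\ $x$.

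A cube of generation $i$ has $2^{n(k-i)}$ descendants of generation $k$. Therefore
\begin{equation}\label{tail}
\omega\big(h_k-h_i>n(k-i)+\tau\ \big|\ \F_i\big)\le2^{-\tau},\qquad\tau\ge0 .
\end{equation}
Put $\xi_k=h_k-h_{k-1}\ge0$ for $k\ge1$, and $\xi_k=0$ otherwise. By \eqref{tail} and \eqref{lln}, $\limsup N^{-1}\sum_{k\le N}\xi_k^4\le C$ almost everywhere. For large $k$,
\[
\Theta_k\le h_{k+q}-h_{k-s_k}\le(s_k+q)^2\sum_{l\ge1}l^{-2}\xi_{k+q+1-l},
\]
and so
\[
\Theta_k^2\le(s_k+q)^8+C\sum_{l\ge1}l^{-2}\xi_{k+q+1-l}^4 .
\]
Together with \eqref{sk}, this proves the first claim in (b). Both $Q_k(x)$ and $B(x,2^{-k})$ contain $Q_{k+q}(x)$ and lie in $B(x,2^{q-k})$. Hence $|h_k-\bar h_k|\le\Theta_k$, which gives the rest of (b).

For (c), take $\tau=3\log k$ in \eqref{tail}, sum over $i\le k$ and over $k$, and use the Borel--Cantelli lemma and (b).
\end{proof}

\section{The case of Cantor sets}

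In this section we show that every point of $\mathcal R(D)$ is realized by the complement of a Cantor set.

For $k\ge1$ let $\mathcal T_k$ be a $\delta_k$-template, where $\delta_0\ge\delta_1\ge\delta_2\ge\cdots$. Its data carry the extra index $k$. Put $S_{k,i}(y)=x_{k,i}+\rho_{k,i}y$. For a word $w=i_1\dots i_k$, let $S_w=S_{1,i_1}\circ\dots\circ S_{k,i_k}$, and let $\rho_w$ be the ratio of this similarity. Define
\[
K=\bigcap_{k\ge1}\ \bigcup_{|w|=k}S_w(B(0,R)).
\]
Let $K^{(k)}$ be the set built in the same way from $\mathcal T_{k+1},\mathcal T_{k+2},\dots$, and put $K_w=S_w(K^{(k)})$. The balls of a template are disjoint and $\rho_{k,i}\le\delta_ks_{k,i}$. Hence
\begin{equation}\label{sep}
K\cap B(S_w(0),\rho_w/\delta_k)=K_w,\qquad K\cap B(x,2R\rho_w)=K_w\quad\text{for }x\in K_w .
\end{equation}

The set $\Omega=\R^n\setminus K$ is an increasing union of connected open sets, so it is a domain. The measure $\mu_K$ is the balayage onto $K$ of the equilibrium measure of $B(0,2R)$. By Harnack's inequality, the harmonic measure of $\Omega$ lies between two positive multiples of $\mu_K$. We may therefore compute local dimensions with $\mu=\mu_K/\cp K$.

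For $x\in K_w$ with $|w|=k$, put
\[
\hat h_k(x)=-\log\mu(K_w),\qquad \hat\tau_k(x)=-\log\rho_w .
\]
Let $E_k$ denote conditional expectation under $\mu$ given the word of length $k$.

\begin{lem}\label{L:cantor}
We have $\cp K^{(k)}\ge1/2$ for all $k\ge0$. If $|w|=k\ge1$ and $\mu(K_w)>0$, then
\begin{equation}\label{child}
\sum_i\Big|\frac{\mu(K_{wi})}{\mu(K_w)}-p_{k+1,i}\Big|\le C\delta_k,\qquad
\frac{\mu(K_{wi})}{\mu(K_w)}\le C\rho_{k+1,i}^{\,n-2}.
\end{equation}
Moreover
\begin{equation}\label{means}
\big|E_k[\hat h_{k+1}-\hat h_k]-H_{k+1}\big|+\big|E_k[\hat\tau_{k+1}-\hat\tau_k]-\chi_{k+1}\big|\le C(1+\delta_k\Lambda_{k+1}),
\end{equation}
and both increments have second moments at most $C\Lambda_{k+1}^2$.
\end{lem}

\begin{proof}
Start with $E=B(0,R)$, apply Lemma \ref{L:step} successively to $\mathcal T_N,\mathcal T_{N-1},\dots,\mathcal T_{k+1}$, and let $N\to\infty$. This gives
\[
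\cp K^{(k)}\ge1/2,\qquad |\cp K^{(k)}-1|\le C\delta_{k+1}.
\]
Apply the lemma once more, with $E=K^{(k+1)}$. It shows that the normalized equilibrium measure of $K_w$ gives the sets $K_{wi}$ the masses $p_{k+1,i}$, up to a total error $C\delta_{k+1}$. By \eqref{sep}, Lemma \ref{L:isol} applies with $F=K_w$, and \eqref{child} follows.

By Fano's inequality applied to a maximal coupling, the entropies of two probability vectors $p,p'$ of length $N$ differ by at most $1+\|p-p'\|\log N$. Together with \eqref{child} and Remark \ref{R:basic}(i), this gives \eqref{means}. Finally, $\hat\tau_{k+1}-\hat\tau_k\le\Lambda_{k+1}$. If $\mathcal T_{k+1}$ has $N$ balls, then, as in \eqref{tail},
\begin{equation}\label{tail2}
\mu(\hat h_{k+1}-\hat h_k>\log N+\tau)\le2^{-\tau}.
\end{equation}
This bounds the second moments.
\end{proof}

\begin{prp}\label{P:cdc}
For every $d<D$ there is a domain with the CDC whose harmonic measure satisfies $\ld\ge d$ almost everywhere.
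\end{prp}

\begin{proof}
Let all the $\mathcal T_k$ be equal to one $\e$-fine template. By \eqref{means} and \eqref{lln},
\[
\liminf_{k\to\infty}\hat h_k/\hat\tau_k\ge H/\chi-C\e\qquad\mu\text{-a.e.}
\]
The increments of $\hat\tau_k$ are bounded, so \eqref{sep} shows that the left side equals $\ld$. By \eqref{defD} we can make the right side larger than $d$. Every ball $B(x,r)$ with $x\in K$ and $r\le1$ contains a set $K_w$ with $\rho_w\ge c2^{-\Lambda}r$. Since $\cp K_w\ge\rho_w^{n-2}/2$, the CDC holds.
\end{proof}

\vskip 0.3cm

The main result of this section is obtained by alternating nearly optimal templates with those of Lemma \ref{L:dust}.

\begin{thm}\label{T:real}
For every $(s,t)\in\mathcal R(D)$ there is a compact totally disconnected set $K$ of positive capacity such that the harmonic measure of $\R^n\setminus K$ satisfies $(\ld,\ud)=(s,t)$ almost everywhere.
\end{thm}

\begin{proof}
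We first choose a target profile. Let $\beta,\vartheta$ be as in \eqref{param}. Put $\ell_j=j^2$ if $\vartheta=0$, $\ell_j=(1-\vartheta)^{-j}$ if $0<\vartheta<1$, and $\ell_j=j!$ if $\vartheta=1$. Then $\ell_j/(\ell_1+\dots+\ell_j)\to\vartheta$. Set
\[
A_j=(1-\beta)\ell_j+j,\qquad A_j'=\beta\ell_j+j .
\]
Define a continuous piecewise linear function $F$ on $[0,\infty)$, with $F(0)=0$, in successive cycles. In cycle $j$ it first rises by $A_j$ with slope $D$. It then rises by $A_j'$ with slope $n$. Finally it stays constant on an interval of length $A_j'(\frac1{n-2}-\frac1n)$.

By \eqref{param}, $\tau/F(\tau)$ tends to $1/s$ along the right endpoints of the constant pieces, and to $1/t$ along their left endpoints. At the end of each cycle $F(\tau)/\tau\le D\le n$. So this ratio is nondecreasing on the first two pieces of the next cycle, and it decreases on the third. Consequently
\[
\liminf_{\tau\to\infty}F(\tau)/\tau=s,\qquad \limsup_{\tau\to\infty}F(\tau)/\tau=t .
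\]
It is therefore enough to construct $K$ such that, for $\mu$-a.e.\ $x$,
\begin{equation}\label{profile}
\hat F(\tau):=-\log\mu(B(x,2R\,2^{-\tau}))=F(\tau)+o(\tau).
\end{equation}

\vskip 0.3cm

Next we choose the templates. By \eqref{defD} there are $\e_m$-fine $\delta^{(m)}$-templates $\mathcal E_m$ with $\e_m\to0$, $\delta^{(m)}\downarrow0$ and $H(\mathcal E_m)/\chi(\mathcal E_m)\to D$. Let $m(j)$ be nondecreasing and tend to infinity so slowly that, with $\delta=\delta^{(m(j))}$,
\[
\Lambda(\mathcal E_{m(j)})+l_\delta+\log C_\delta=O(\log j).
\]
Here $l_\delta$ and $C_\delta$ are the constants of Lemma \ref{L:dust}. Cycle $j$ of the sequence $(\mathcal T_k)$ consists of $\lceil A_j/H(\mathcal E_{m(j)})\rceil$ copies of $\mathcal E_{m(j)}$, which we call short steps. They are followed by one long step $\mathcal D(\delta,l_j)$, where $l_j=l_\delta+\lceil A_j'/n\rceil$.

Suppose that the long step of cycle $j$ leads from level $k$ to level $k+1$. We use Lemma \ref{L:dust}, the second bound in \eqref{child}, and \eqref{tail2} with $\tau=2\log j$. By the Borel--Cantelli lemma, almost surely
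\begin{equation}\label{long}
\hat\tau_{k+1}-\hat\tau_k=\frac{A_j'}{n-2}+O(\log j),\qquad \hat h_{k+1}-\hat h_k=A_j'+O(\log j).
\end{equation}
In particular $\hat\tau_k\ge cj^2$ throughout cycle $j$ when $j$ is large. So errors of size $O(\log j)$ in each cycle add up to $o(\hat\tau_k)$.

In a short step, \eqref{means} shows that the conditional means of the two increments are $(1+o(1))H$ and $(1+o(1))\chi$. The only exception is the first step of a cycle, where the error is $O(\log j)$. The second moments in short steps are $O(\log^2k)$. So by \eqref{lln}, the centred increments of the short steps up to level $k$ add up to $o(k)=o(\hat\tau_k)$.

It follows that, almost surely, the point $(\hat\tau_k,\hat h_k)$ lies within $o(\hat\tau_k)$ of the graph of $F$. At the beginning and at the end of a long step it lies within $o(\hat\tau_k)$ of the corresponding vertex of that graph.

\vskip 0.3cm

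Finally we fill in the intermediate scales. The function $\hat F$ is nondecreasing, $F$ is Lipschitz, and $\hat F(\hat\tau_k)=\hat h_k$ by \eqref{sep}. This proves \eqref{profile} across short steps.

Consider the long step of cycle $j$, starting from $K_w\ni x$ with $|w|=k$. Let $0\le\varsigma\le l_j$. By comparing volumes, the ball $B(x,2R\rho_w2^{-\varsigma})$ meets at most $2^{n(l_j-\varsigma)+O(\log j)}$ of the sets $K_{wi}$. By \eqref{child}, each of them has measure at most $2^{-nl_j+O(\log j)}\mu(K_w)$. This gives the first inequality in
\[
\hat h_k+n\varsigma-O(\log j)\ \le\ \hat F(\hat\tau_k+\varsigma)\ \le\ \hat h_k+n\varsigma+o(\hat\tau_k+\varsigma).
\]
The second is Lemma \ref{L:grid}(c), applied to $\mu$. For $\hat\tau_k+l_j\le\tau\le\hat\tau_{k+1}$, monotonicity and \eqref{long} now give $\hat F(\tau)=\hat h_k+A_j'+O(\log j)$. So \eqref{profile} holds across long steps as well.
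\end{proof}

\section{The case of general domains}

We now show that no harmonic measure has local dimensions outside $\mathcal R(D)$. In the next two propositions we fix a number $D'>D$ and put
\[
\kappa=1-\frac{n-2}{D'}\in(0,1).
\]

Let $Q=(-\frac12,\frac12)^n$, and let $Q^\eta=\{x\in Q:\dist(x,\partial Q)\ge\eta\}$. For a probability measure $\nu$ on $Q$, let $H_T(\nu)$ be its entropy with respect to the dyadic cubes of side $2^{-T}$. Let $3Q_T(x)$ be the closed cube concentric with $Q_T(x)$ and with three times its side.

The first proposition bounds the decay of a subharmonic function by the entropy of its Riesz measure.

\begin{prp}\label{P:block}
There is $\e_0=\e_0(n,D')>0$ with the following property. Let $0<\e\le\e_0$, $0<\eta\le1/4$ and $M\ge1$, and let $T\ge T_0(n,D',\e,\eta,M)$ be an integer. Suppose that $u$ is subharmonic in $Q$, that $0\le u\le M$, and that $\nu=Lu$ is a probability measure with $\nu(Q\setminus Q^\eta)\le\e$. Put
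\[
Z(x)=\log\frac{M}{\sup_{3Q_T(x)}u}\quad(x\in Q^\eta),\qquad \Sigma=\{x\in Q^\eta:Z(x)\le3T\}.
\]
Then $\nu(\Sigma)\ge1-2\e$ and
\begin{equation}\label{block}
\int_\Sigma Z\,d\nu\le\kappa H_T(\nu)+C\e T .
\end{equation}
\end{prp}

\begin{proof}
In this proof $O(1)$ denotes a quantity bounded in terms of $n,\e,\eta,M$ only. It does not depend on $u$ or $T$.

Let $x\in Q^\eta\setminus\Sigma$. By \eqref{jensen},
\[
M2^{-3T}\ge W_\nu(x,2^{-T})\ge c\,2^{(n-2)T}\nu(Q_{T+q}(x)).
\]
Summing over the cubes of generation $T+q$ gives $\nu(Q^\eta\setminus\Sigma)\le CM2^{-T}$. This proves the first claim. To prove \eqref{block} we will turn $u$ into a template.

\vskip 0.3cm

\emph{Step 1: extension to the whole space.}
Let $\psi$ be a smooth radial probability density that is positive exactly on the open unit ball. Put $\psi_r=r^{-n}\psi(\cdot/r)$, $u_r=u*\psi_r$ and $\nu_r=\nu*\psi_r$. The kernel $\Phi=|\cdot|^{2-n}-U^\psi$ is positive in the open unit ball and vanishes outside it. Put $\Phi_r=r^{2-n}\Phi(\cdot/r)$. By the Riesz decomposition,
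\begin{equation}\label{moll}
u_r=u+\Phi_r*\nu\quad\text{on }Q^{2r},\qquad\text{and}\qquad \|\Phi_r\|_{W^{1,1}}\le Cr\quad\text{for }r\le1 .
\end{equation}

Average the equilibrium measures of the cubes $t\overline Q$ over $t\in[1-0.8\eta,\,3/2]$, and convolve the result with $\psi_{\eta/20}$. Call the resulting function $f_0$, and put $P=1-U^{f_0}$. Then $f_0\ge0$ is smooth and supported in $B(0,\sqrt n)$, and $m_0:=\int f_0\ge4^{2-n}$. We have $0\le P\le1$, and $P=0$ on $Q^{0.45\eta}$. The equilibrium measure of a cube has the whole boundary as its support, so $f_0>0$ on $\overline Q\setminus Q^{0.4\eta}$.

Choose smooth cutoffs with values in $[0,1]$. Let $\zeta_1=1$ on $Q^{0.6\eta}$, with support in $Q^{0.5\eta}$. Let $\zeta_2=1$ on $Q^{0.3\eta}$, with support in $Q^{0.2\eta}$. Put $r=2^{-T}/3$. With constants $r_0\le\eta/100$ and $A\ge\max(M,4^{n-2})$ to be chosen, define
\[
v=P+A^{-1}\big(\zeta_1u_r+(\zeta_2-\zeta_1)u_{r_0}\big),\qquad f=Lv .
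\]
We take $T$ so large that $r\le r_0$. Then $0\le v\le2$. Since $v-P$ has compact support, $v=1-U^f$ and $\int f=m_0$. With the notation $[L,\zeta]z=L(\zeta z)-\zeta Lz$, we have
\[
Af=\zeta_1\nu_r+(\zeta_2-\zeta_1)\nu_{r_0}+[L,\zeta_1](u_r-u_{r_0})+[L,\zeta_2]u_{r_0}+Af_0 .
\]
By \eqref{moll} we can fix $r_0$, independently of $u$ and $T$, so that the third term has $L^1$ norm at most $\e$. The fourth term is then $O(1)$, and it is supported in a fixed compact set on which $f_0>0$. So we can fix $A=O(1)$ such that this term is at most $Af_0/2$ in absolute value. Using $\nu(Q\setminus Q^\eta)\le\e$, we obtain
\begin{equation}\label{decomp}
f=A^{-1}\nu_r\mathbf 1_{Q^{0.8\eta}}+f_1+f_2,\qquad \|f_1\|\le3\e/A,\qquad f_0/2\le f_2\le2f_0,
\end{equation}
where $f_1\ge0$ outside $Q^{0.5\eta}$.

\vskip 0.3cm

\emph{Step 2: regular points.}
Let
\[
Y_1=\big\{y\in Q^{0.8\eta}:\ \nu_r(y)\ge\e\max\big(1,\,r^{-n}\nu(B(y,4r))\big)\big\}.
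\]
By Fubini's theorem, $\int_{Q^{0.8\eta}\setminus Y_1}\nu_r\le C\e$. Let $y\in Y_1$. On $B(y,r)$ we have $Av=u_r$, $Af=\nu_r$, and
\[
r|\nabla\nu_r|\le Cr^{-n}\nu(B(y,2r))\le C_\e\nu_r(y).
\]
On the unit ball $\psi\le\e/2+C_\e\Phi$. Together with \eqref{moll}, this gives $\nu_r(y)\le\frac12\nu_r(y)+C_\e r^{-2}u_r(y)$. Hence
\[
r^2\nu_r(y)\le C_\e u_r(y).
\]
The spherical means of $u$ are nonnegative and nondecreasing, so $u(y)+W_\nu(y,r/2)\le Cu_r(y)$. Therefore \eqref{jensen} gives, on $B(y,r)$,
\[
r|\nabla u_r|\le C\sup_{B(y,2r)}u\le C\big(u_r(y)+r^{2-n}\nu(B(y,4r))\big)\le C_\e u_r(y).
\]
Thus every point of $Y_1$ is $c_\e r$-regular.

Next let $Y_2=\{f_0\ge\tau,\ P\ge\tau\}$. Since $f_0=LP$ vanishes a.e.\ on $\{P=0\}$, we can fix $\tau>0$ such that $\int_{\R^n\setminus Y_2}f_0\le\e/A$. The set $Y_2$ does not meet $Q^{0.45\eta}$. In its $\eta/100$-neighbourhood, $v=P+A^{-1}\zeta_2u_{r_0}$ has $C^3$ norm $O(1)$. On $Y_2$ itself, $v\ge\tau$ and $f\ge\tau/2$. So all points of $Y_2$ are $\ell$-regular for some $\ell>0$ independent of $u$ and $T$.

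Put $p=1/(Am_0)\le1$. By \eqref{decomp}, the integral of $|f|$ outside $Y_1\cup Y_2$ is at most $C\e p\int f$. We apply Lemma \ref{L:discr} with $\delta=C\e p$. For $\mathcal V$ we take the dyadic cubes of side $2^{-T-q_1}$ that meet $Y_1$, together with those of side $2^{-q_1}$ that meet $Y_2$. Here $q_1=O(1)$ is large. Cubes of the first kind lie in $Q^{0.7\eta}$, and cubes of the second kind lie outside $Q^{0.5\eta}$. We call the corresponding balls $B(y_i,t_i)$ inner and outer. The result is a $C\e p$-template.

\vskip 0.3cm

\emph{Step 3: the entropy of the template.}
Let $X$ have law $\nu$, and let $\xi$ be independent of $X$ with density $\psi$. Then $X+r\xi$ has density $\nu_r$. Let $I$ be the index of the inner ball that contains $X+r\xi$, and put $I=0$ if there is none. Write $w_i$ for the probability that $I=i$. Then $w_0\le C\e$. For inner balls,
\[
p_i=p'w_i,\qquad\text{where }\ p'=\frac1{Am}\ \text{ and }\ |p'-p|\le C\e p .
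\]

Inner balls satisfy $p_i\ge2^{-nT-O(1)}$, $\rho_i\le2^{-T}$ and $\lambda_i\le1$. There are $O(1)$ outer balls, and they satisfy $p_i\ge2^{-O(1)}$ and $\lambda_i\le2$. Hence
\[
\Lambda\le nT+O(1),\qquad \chi\ge pT/2 .
\]
So the template is $C\e$-fine for large $T$, with $C$ depending only on $n$. If $\e_0$ is small, \eqref{defD} gives $H\le D'\chi$. By \eqref{gain}, this means
\begin{equation}\label{useD}
\sum_ip_i\log\frac1{\lambda_i}\le\kappa H .
\end{equation}

Given $Q_T(X)$, the index $I$ can take only $O(1)$ values. So the entropy of $I$ is at most $H_T(\nu)+O(1)$, and
\[
H\le p'H_T(\nu)+O(1).
\]
On the other hand, suppose that $X\in\Sigma$ and $I=i\ne0$. Then $|y_i-X|\le2r$, so $B(y_i,r)\subset3Q_T(X)$ and $\lambda_i=u_r(y_i)/A\le2^{-Z(X)}$. Since $0\le Z\le3T$ on $\Sigma$, we get
\[
\sum_ip_i\log\frac1{\lambda_i}\ge p'\Big(\int_\Sigma Z\,d\nu-3Tw_0\Big)-1 .
\]
Insert the last two estimates into \eqref{useD} and divide by $p'$. As $1/p'=O(1)$, this proves \eqref{block} for large $T$.
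\end{proof}

\vskip 0.3cm

From now on $\Omega$ is an arbitrary domain with non-polar complement. We multiply its harmonic measure $\omega$ and its Green function $u$ by the same constant, so that $\omega$ is a probability measure. We use the grid of Lemma \ref{L:grid} and the notation \eqref{defh}.

Fix $k_0$ with $2^{q-k_0}<\dist(x_0,\Omega^c)$. For $\omega$-a.e.\ $x$ we have $u(x)=0$. So, for $k\ge k_0-q$, the numbers
\[
W_k=W_\omega(x,2^{-k}),\qquad g_k=-\log W_k,\qquad a_k=2^{(n-2)k}\,\omega(B(x,2^{-k}))
\]
are finite, and $W_k$ decreases to $0$. The definition of $W_\omega$ gives
\begin{equation}\label{Wa}
c\,a_{k+1}\le W_k-W_{k+1}\le Ca_k .
\end{equation}
For $k\ge k_0$ it also gives
\begin{equation}\label{WTheta}
W_{k-q}-W_{k+1}\le C2^{\Theta_k}2^{(n-2)k}\omega(Q_{k+q}(x))\le C2^{\Theta_k}W_{k+1}.
\end{equation}
In particular
\begin{equation}\label{incr}
0\le g_{k+1}-g_k\le C+\Theta_k .
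\end{equation}

\begin{prp}\label{P:avg}
For $\omega$-a.e.\ $x$ we have $g_N\le\kappa h_N+o(N)$ as $N\to\infty$.
\end{prp}

\begin{proof}
Fix a small $\e\le\e_0$. Choose $\eta=2^{-j}\le\e^2$, put $M=2^{1/\e}/\e$, and choose an integer $T\ge\max\{T_0,(j+q+1)/\e\}$. Write $Q_k=Q_k(x)$. Call $k\ge k_0$ \emph{good} if
\begin{gather}
\omega\{y\in Q_k:\dist(y,\partial Q_k)<\eta2^{-k}\}\le\e\,\omega(Q_k),\label{good1}\\
\sup_{Q_k}u\le M2^{(n-2)k}\omega(Q_k).\label{good2}
\end{gather}
Suppose that $k$ is good. Map the interior of $Q_k$ onto $Q$ by a translation and a dilation, and divide $u$ by $2^{(n-2)k}\omega(Q_k)$. The resulting function satisfies the hypotheses of Proposition \ref{P:block}. Call $k$ \emph{successful} if the image of $x$ belongs to $\Sigma$, and in that case let $Z_k$ be the value of $Z$ at that point.

For a successful $k$, \eqref{jensen} gives $\sup_{Q_k}u\ge W_{k+j+1}$ and $\sup_{3Q_{k+T}}u\le CW_{k+T-q}$. Therefore
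\begin{equation}\label{Zg}
g_{k+T-q}-g_{k+j+1}\le Z_k+C .
\end{equation}

Let $k_1$ be the first good index, and let $k_{i+1}$ be the first good index that is at least $k_i+T$. The sequence may be finite or empty. We call the $k_i$ starts, and the intervals $[k_i,k_i+T)$ blocks. Every good index lies in a block. The event that $k$ is a start belongs to $\F_k$. Up to null sets, its success and the value $Z_k$ are $\F_{k+T}$-measurable. At a start $k$, Proposition \ref{P:block} says that the conditional probability of success given $\F_k$ is at least $1-2\e$, and that
\[
E\big[Z_k\mathbf 1_{\{k\text{ successful}\}}-\kappa(h_{k+T}-h_k)\ \big|\ \F_k\big]\le C\e T .
\]
By \eqref{tail}, the variables involved have bounded second moments.

Let $J$ be the union of the intervals $[k+j+1,\,k+T-q)$ over all successful starts $k$. The blocks are disjoint, $h_k$ is nonnegative and nondecreasing, and $h_{N+T}=h_N+o(N)$. So \eqref{Zg} and \eqref{lln} give, almost everywhere,
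\begin{equation}\label{sumJ}
\sum_{l\in J,\ l<N}(g_{l+1}-g_l)\le\kappa h_N+C\e N+o(N).
\end{equation}

\vskip 0.3cm

It remains to estimate the increments outside $J$. Let $J'$ be the union of the following three sets of indices $l\ge k_0$.
\begin{itemize}
\item The indices that lie in a block but not in $J$. By \eqref{lln}, their upper density is at most $2\e+(j+q+1)/T\le3\e$.
\item The indices at which \eqref{good1} fails. By Lemma \ref{L:grid}(a), \eqref{lln} and Markov's inequality, their upper density is at most $2n\eta/\e\le2n\e$.
\item The indices with $\Theta_l>1/\e$. By Lemma \ref{L:grid}(b), their upper density is at most $C\e^2$.
\end{itemize}
By \eqref{incr}, Lemma \ref{L:grid}(b) and the Cauchy--Schwarz inequality,
\begin{equation}\label{sumJ'}
\sum_{l\in J',\ l<N}(g_{l+1}-g_l)\le C\sqrt\e\,N+o(N).
\end{equation}

Finally let $l\ge k_0$ lie outside $J\cup J'$. It lies in no block, so it is not good. Since \eqref{good1} holds at $l$, condition \eqref{good2} must fail. Also $2^{\Theta_l}\le\e M$. Hence \eqref{WTheta} and \eqref{jensen} give
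\[
W_{l-q}-W_{l+1}\le C\e M2^{(n-2)l}\omega(Q_l)\le C\e\sup_{Q_l}u\le C\e W_{l-q}.
\]
So $g_{l+1}-g_l\le C\e$ for such $l$. Adding these increments to \eqref{sumJ} and \eqref{sumJ'}, we obtain
\[
\limsup_{N\to\infty}\frac{g_N-\kappa h_N}{N}\le C\sqrt\e\qquad\omega\text{-a.e.}
\]
Now let $\e\to0$ along a sequence.
\end{proof}

\begin{prp}\label{P:key}
For $\omega$-a.e.\ $x$ we have $\limsup_{k\to\infty}g_k/k\le D-n+2$.
\end{prp}

\begin{proof}
Let $D'>D$, $\gamma'=D'-n+2$ and $\gamma''>\gamma'$. Then $1/\kappa-1=(n-2)/\gamma'$. By \eqref{Wa}, Proposition \ref{P:avg} and Lemma \ref{L:grid}(b),
\[
\log\frac{W_k-W_{k+1}}{W_k}\le C+(n-2)k-\bar h_k+g_k\le(n-2)\Big(k-\frac{g_k}{\gamma'}\Big)+o(k).
\]
Consider the sequence $g_k-\gamma''k$ for large $k$. When it is nonnegative, the last estimate shows that $g_{k+1}-g_k$ is exponentially small in $k$. So the sequence decreases by at least $\gamma''/2$ at that step. When it is negative, it increases by at most $C+\Theta_k=o(k)$, by \eqref{incr}. Hence $\limsup g_k/k\le\gamma''$. Let $D'\downarrow D$ and $\gamma''\downarrow D-n+2$ along sequences.
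\end{proof}

\vskip 0.3cm

We can now prove the two main theorems.

\begin{thm}\label{T:main}
Let $n\ge3$.
\begin{itemize}
\item[(i)] Let $\Omega\subset\R^n$ be a domain with non-polar complement. For $\omega$-a.e.\ $x$, the estimate \eqref{key} holds, and $(s,t)=(\ld(x),\ud(x))$ satisfies
\[
n-2\le s\le t,\qquad \frac nt-1\ \ge\ \frac{b_n}{2-b_n}\Big(1-\frac{n-2}{s}\Big).
\]
\item[(ii)] For every pair $(s,t)$ satisfying these inequalities, there is a domain in $\R^n$ whose harmonic measure has $(\ld,\ud)=(s,t)$ almost everywhere.
\end{itemize}
\end{thm}

\begin{proof}
Fix $\Omega$ and a typical point $x$. Then $s=\liminf\bar h_k/k$ and $t=\limsup\bar h_k/k$. By \eqref{Wa} the sequence $a_k$ is bounded, so $s\ge n-2$. By Lemma \ref{L:grid}(c), $t\le n$.

We first show that
\begin{equation}\label{first}
g_k\ge\Big(1-\frac{n-2}s\Big)\bar h_k-o(k).
\end{equation}
This is clear if $s=n-2$. Otherwise let $n-2<s'<s$. For large $k$, \eqref{Wa} gives
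\[
W_k\le C\sum_{l\ge k}2^{(n-2)l}\min\{2^{-\bar h_k},2^{-s'l}\}\le C_{s'}\,2^{-(1-(n-2)/s')\bar h_k},
\]
where we split the sum at $l=\bar h_k/s'$. Since $\bar h_k=O(k)$, letting $s'\uparrow s$ proves \eqref{first}.

By \eqref{first} and Proposition \ref{P:key}, $s-n+2\le D-n+2$. The domain was arbitrary, so $d_n\le D$. Proposition \ref{P:cdc} gives $D\le d_n$. Thus $D=d_n$. Now \eqref{key} follows from Proposition \ref{P:key} and the monotonicity of $W$, and part (ii) is Theorem \ref{T:real}.

\vskip 0.3cm

It remains to prove the last inequality in (i). Put $\gamma=2-b_n\ge1$ and let $\gamma'>\gamma$. For large $k$ set $i=\lfloor(g_k-1)/\gamma'\rfloor$. Then $i\to\infty$ as $k\to\infty$. By Proposition \ref{P:key}, $i<k$ and $g_i\le\gamma'i\le g_k-1$. Hence $W_k\le W_i-W_k$.

By Lemma \ref{L:grid}(c), $a_l\le a_k2^{2(k-l)+o(k)}$ uniformly in $i\le l\le k$. So \eqref{Wa} gives
\[
2^{-g_k}\le C\sum_{l=i}^{k-1}a_l\le a_k\,2^{2(k-i)+o(k)}=2^{\,nk-\bar h_k-2i+o(k)}.
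\]
Take logarithms and let $\gamma'\downarrow\gamma$. Since $2/\gamma-1=b_n/(2-b_n)$, we find
\begin{equation}\label{second}
\bar h_k+\frac{b_n}{2-b_n}\,g_k\le nk+o(k).
\end{equation}
Combining \eqref{first} and \eqref{second}, we get
\[
t\Big[1+\frac{b_n}{2-b_n}\Big(1-\frac{n-2}s\Big)\Big]\le n,
\]
which is the desired inequality.
\end{proof}

\begin{remark}
The proof did not use Bourgain's theorem. That theorem, $b_n>0$, is what turns the inequality into a strict drop. If the lower Hausdorff dimension of $\omega$ is $s>n-2$, then
\[
\dim_P\omega\le n-\frac{n\,b_n\,(s-n+2)}{(n-2)(2-b_n)+2(s-n+2)}<n .
\]
By part (ii), the first inequality is an equality for some domain, for each $s\in(n-2,d_n]$.
\end{remark}

\begin{thm}\label{T:cdc}
Let $\Omega\subset\R^n$, $n\ge3$, be a domain with non-polar complement. For $\omega$-a.e.\ $x$,
\begin{equation}\label{capbound}
\ud(x)\le2-b_n+\limsup_{r\to0}\frac{\log\cp(\Omega^c\cap B(x,r))}{\log r}.
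\end{equation}
In particular, if $\Omega$ satisfies the CDC, then $\dim_P\omega\le n-b_n$. No smaller bound holds for all domains with the CDC.
\end{thm}

\begin{proof}
We use a standard comparison between the Green function and harmonic measure. Let $x\in\partial\Omega$ satisfy $u(x)=0$, let $r$ be small, and put $E=\Omega^c\cap B(x,r)$. Let $\varphi\ge0$ be the least harmonic majorant of $u$ in the interior of $B(x,2r)$. Then $\varphi(x)=W_\omega(x,2r)$. By the Riesz decomposition, $\varphi-u\le U^{\omega'}$, where $\omega'=\omega|_{B(x,2r)}$. Since $u=0$ q.e.\ on $E$, Harnack's inequality gives
\[
c\,W_\omega(x,2r)\cp E\le\int\varphi\,d\mu_E\le\int U^{\omega'}d\mu_E=\int U^{\mu_E}d\omega'\le\omega(B(x,2r)).
\]
Together with \eqref{key}, this proves \eqref{capbound}.

Under the CDC, the upper limit in \eqref{capbound} equals $n-2$, so $\ud\le n-b_n$ almost everywhere. The bound is optimal by Proposition \ref{P:cdc}, because $\ud\ge\ld$ and $D=n-b_n$.
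\end{proof}

\end{document}
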